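\documentclass[11pt,a4paper,reqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[a4paper,total={6.5in,9.5in}]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{algo}{Algorithm}
\newtheorem{remark}{Remark}
\newcommand{\PR}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\C}{\mathscr{C}}
\newcommand{\ind}[1]{\mathbf{1}_{\{#1\}}}
\newcommand{\dto}{\xrightarrow{\mathcal{L}}}
\newcommand{\pto}{\xrightarrow{\PR}}
\newcommand{\OP}{O_{\PR}}
\newcommand{\oP}{o_{\PR}}
\newcommand{\elltwo}{\ell^2_{\downarrow}}
\newcommand{\bxi}{\boldsymbol{\xi}}

\begin{document}

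\title{Critical window for mean-field forest fires:\\ a stationary Gaussian location}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the mean-field forest fire and mean-field frozen percolation. In both models an Erd\H{o}s--R\'enyi graph process on $n$ vertices is held near criticality by lightning, which hits each vertex at rate $\lambda_n$. For $\lambda_n=\gamma n^{-1/3}$ and any time after gelation, we show that the largest components have size of order $n^{2/3}$. Their re-scaled sizes converge to the excursion lengths of a Brownian motion with parabolic drift, in which the linear coefficient is an explicit Gaussian random variable. The location of the graph in the critical window converges to a stationary Markov process, and the component sizes converge, in finite-dimensional distributions, to a stationary multiplicative coalescent with linear deletion. This proves the conjectured critical limit for frozen percolation, and shows that the forest fire has the same limit. For $n^{-1}\ll\lambda_n\ll n^{-1/3}$, the largest component divided by $\sqrt{n/\lambda_n}$ converges to the positive part of a centered Gaussian.
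\end{abstract}

\noindent\emph{Keywords and phrases.} Self-organized criticality, forest fire, frozen percolation, critical window, multiplicative coalescent with linear deletion.

\section{Introduction}

The Erd\H{o}s--R\'enyi random graph is critical only if its edge density is tuned to within a relative error of order $n^{-1/3}$. Aldous \cite{A97} described the components inside this \emph{critical window} by means of a Brownian motion with parabolic drift, and their evolution by means of the multiplicative coalescent.

Some graph processes reach the critical point without tuning. In the \emph{mean-field forest fire} of R\'ath and T\'oth \cite{RT09}, edges arrive as in the Erd\H{o}s--R\'enyi process, and a component loses all its edges when lightning hits one of its vertices. In \emph{mean-field frozen percolation} \cite{R09}, the component is removed for good. If the lightning rate per vertex satisfies $n^{-1}\ll\lambda_n\ll1$, then in both models the component of a typical vertex has a critical size distribution at all times after gelation. This is known as \emph{self-organized criticality}.

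These results concern components of bounded size. They do not say whether the graph stays inside the critical window, or what its largest components look like. The rate at which fires and edge arrivals should balance inside the window is $\lambda_n\asymp n^{-1/3}$. Martin and R\'ath \cite{MR17} introduced the multiplicative coalescent with linear deletion as the natural limit in this regime. R\'ath, Sz\H{o}ke and Yeo \cite{RSY26} recently analyzed the window process of slightly subcritical frozen percolation, and they list the component and stationary window-process limits at $\lambda_n\asymp n^{-1/3}$ as conjectural.

\subsubsection*{Our contribution}
We prove these limits, both for frozen percolation and for the forest fire. The forest fire is the harder case, because burnt vertices return and make the graph inhomogeneous. We also identify the stationary location in the window as an exact Gaussian. The same proof covers all smaller lightning rates with $n\lambda_n\to\infty$.

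The method adapts that of Dhara, van der Hofstad, van Leeuwaarden and Sen \cite{DHLS17} for the critical configuration model. They compute the drift of an exploration walk from the composition of the explored vertices, and they use that the unexplored graph is a model of the same kind with a smaller criticality parameter. For the dynamics, they modify the graph process into an exact coalescent and compare $\ell^2$-norms. Here each fire acts as the exploration of one component, so the drop in the criticality parameter becomes the jump of a Markov process.

\section{Definitions and notation}\label{sec:notation}

We write $\pto$ and $\dto$ for convergence in probability and in law, and use $\OP$, $\oP$ and ``with high probability'' (whp) in the usual way. Put $w_+=\max(w,0)$ and $[n]=\{1,\dots,n\}$. The space of non-increasing, non-negative, square-summable sequences, with the $\ell^2$ metric, is denoted by $\elltwo$.

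Let $B$ be a standard Brownian motion. For $\sigma\ge0$ and $w\in\R$, let $\bxi^\sigma(w)=(\xi^\sigma_i(w))_{i\ge1}\in\elltwo$ be the ordered lengths of the excursions above past minima of
\begin{equation}\label{eq:BM}
 s\mapsto \sigma B(s)+ws-s^2/2 .
\end{equation}
Thus $\bxi^1(w)$ is Aldous' limit, and $\bxi^0(w)=(2w_+,0,0,\dots)$. If $w$ is random, then $B$ is taken independent of it. Janson and Spencer \cite{JS07} showed that the point process $\bxi^1(w)$ has intensity
\begin{equation}\label{eq:intensity}
 \Pi(w,x)=\frac{\Psi(x^{3/2})}{\sqrt{2\pi}\,x^{5/2}}\exp\Big(\frac{(w-x)^3-w^3}{6}\Big),\qquad x>0 .
\end{equation}
Here $\Psi$ is the moment generating function of the area under a standard Brownian excursion, and $\Psi(y)\le C(1+y^2)\e^{y^2/24}$. They also showed that, for each $w$,
\begin{equation}\label{eq:JS}
 \int_\varepsilon^\infty x\,\Pi(w,x)\,\dif x=\sqrt{2/\pi}\,\varepsilon^{-1/2}+w+o(1)\qquad\text{as }\varepsilon\to0 .
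\end{equation}

For $\mu>0$, the \emph{multiplicative coalescent with linear deletion}, MCLD$(\mu)$, is the $\elltwo$-valued Markov process in which blocks of masses $x$ and $y$ merge at rate $xy$, and a block of mass $x$ is deleted at rate $\mu x$ \cite{MR17}. It has the Feller property \cite{R19}: its law at any fixed time depends continuously on the initial state.

For $\sigma\in\{0,1\}$ and $\mu>0$, the \emph{$(\sigma,\mu)$-window process} is the real-valued Markov process with generator
\begin{equation}\label{eq:generator}
 \mathscr{L}f(w)=f'(w)+\mu\,\E\Big[\sum_{i\ge1}\xi_i^\sigma(w)\big(f(w-\xi^\sigma_i(w))-f(w)\big)\Big],\qquad f\in C_c^\infty(\R).
\end{equation}
Proposition~\ref{prop:window} shows that it is well defined and has a unique stationary version.

Finally, for a vector of \emph{ages} $a\in[0,\infty)^n$, define the matrix
\begin{equation}
 K_{ij}=K_{ij}(a)=(a_i\wedge a_j)/n ,\qquad i,j\in[n],
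\end{equation}
and let $\nu(a)$ be its largest eigenvalue. Let $G(a)$ be the random graph on $[n]$ in which the edges $ij$, $i\ne j$, are present independently with probabilities $1-\e^{-K_{ij}}$. We write $\PR_a$ and $\E_a$ for its law and expectation. A sum over $\C$ always runs over the connected components.

\section{Main results}

Start from the empty graph on $[n]$. Every pair of vertices has a Poisson clock of rate $1/n$, and when it rings the edge is added if it is absent. Every vertex has an independent lightning clock of rate $\lambda_n$. When this rings, the component of the vertex \emph{burns} and all its edges are deleted.
\begin{itemize}
\item In the \emph{forest fire}, burnt vertices go on receiving edges. The age $a_i(t)$ is the time since $i$ last burnt, or $t$ if it has never burnt.
\item In \emph{frozen percolation}, burnt vertices are \emph{dead} and stay isolated. We set $a_i(t)=t$ for living vertices and $a_i(t)=0$ for dead ones.
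\end{itemize}
All results below hold for both models.

\begin{assumption}\label{ass}\normalfont One of the following holds:
\begin{enumerate}[(i)]
\item (\emph{Critical lightning}) $\lambda_n=\gamma n^{-1/3}$ for some $\gamma>0$.
\item (\emph{Rare lightning}) $n\lambda_n\to\infty$ and $n^{1/3}\lambda_n\to0$.
\end{enumerate}
\end{assumption}

Fix $t>1$, a time after gelation. For the forest fire with $n^{-1}\ll\lambda_n\ll1$, Crane, R\'ath and Yeo \cite{CRY21} proved that the empirical measure of the ages $a(t)$ converges in probability to a deterministic measure $\pi_t$. They also proved that there is a unique function $\theta_t\geq 0$ with
\begin{equation}\label{eq:theta-t}
 \theta_t(x)=\int (x\wedge y)\,\theta_t(y)\,\pi_t(\dif y),\qquad \int\theta_t\,\dif\pi_t=1 .
\end{equation}
For frozen percolation, put $\pi_t=(1-1/t)\delta_0+(1/t)\delta_t$ and $\theta_t(x)=x\wedge t$. In both models, define
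\begin{equation}
 \bar m_2=\int\theta_t^2\,\dif\pi_t,\qquad \varphi=\Big(\int\theta_t^3\,\dif\pi_t\Big)^{-1}.
\end{equation}
The constant $\varphi$ is the limiting rate of burning at time $t$; see \cite{CRY21}. For frozen percolation, $\varphi=t^{-2}$. We use the parameters
\begin{equation}\label{eq:parameters}
 (N,\sigma,\mu)=\begin{cases}\big(\varphi^{1/3}n^{2/3},\ 1,\ \gamma\varphi^{-1/3}\big)&\text{under Assumption~\ref{ass}\,(i)},\\[2pt]
 \big((\varphi n/\lambda_n)^{1/2},\ 0,\ 1\big)&\text{under Assumption~\ref{ass}\,(ii)}.\end{cases}
\end{equation}
Let $\C_{(1)}(t),\C_{(2)}(t),\dots$ be the components at time $t$, in decreasing order of size.

\subsection{Results at a fixed time}

\begin{theorem}\label{thm:critical}
Fix $t>1$. Under Assumption~\ref{ass}\,(i), with respect to the $\elltwo$ topology,
\begin{equation}
 \varphi^{-1/3}n^{-2/3}\big(|\C_{(j)}(t)|\big)_{j\ge1}\dto\bxi^1(W),
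\end{equation}
where $W$ is Gaussian with mean $-\mu$ and variance $1/(2\mu)$.
\end{theorem}

\begin{theorem}\label{thm:rare}
Fix $t>1$. Under Assumption~\ref{ass}\,(ii), with respect to the $\elltwo$ topology,
\begin{equation}
 \sqrt{\lambda_n/n}\,\big(|\C_{(j)}(t)|\big)_{j\ge1}\dto\big(\sqrt{2\varphi}\,Z_+,0,0,\dots\big),
\end{equation}
where $Z$ is standard Gaussian.
\end{theorem}

\begin{remark}
Integrating \eqref{eq:intensity} against the law of $W$ shows that the limit in Theorem~\ref{thm:critical} has intensity
\[
 \frac{\Psi(x^{3/2})}{\sqrt{2\pi}\,x^{5/2}}\sqrt{\frac{2\mu}{2\mu+x}}\,\exp\Big(-\frac{x^3}{24}-\frac{\mu x^2}{4}-\frac{\mu^2x}{2}\Big).
\]
\end{remark}

\subsection{Results on the dynamics}
For $s\in\R$, put $t_n(s)=t+sN/(\varphi n)$ and define
\begin{equation}
 \mathbf{X}_n(s)=N^{-1}\big(|\C_{(j)}(t_n(s))|\big)_{j\ge1},\qquad W_n(s)=\frac{\varphi\,\bar m_2\, n}{N}\big(\nu(a(t_n(s)))-1\big).
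\end{equation}
The variable $W_n(s)$ is the location of the graph in the window. For frozen percolation, $\nu(a(t))$ is just $t$ times the fraction of living vertices.

\begin{theorem}\label{thm:window}
Fix $t>1$. Under Assumption~\ref{ass}, $(W_n(s))_{s\in\R}$ converges in law, in the Skorohod $J_1$ topology, to the stationary $(\sigma,\mu)$-window process $(W(s))_{s\in\R}$. Each $W(s)$ is Gaussian with mean $-\sigma\mu$ and variance $1/(2\mu)$, and
\begin{equation}\label{eq:joint}
 (W_n(s),\mathbf{X}_n(s))\dto\big(W(s),\bxi^\sigma(W(s))\big)\qquad\text{for every }s\in\R .
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:multiple}
Fix $t>1$ and $s_1<\dots<s_k$. Under Assumption~\ref{ass}, in $(\elltwo)^k$,
\begin{equation}
 (\mathbf{X}_n(s_1),\dots,\mathbf{X}_n(s_k))\dto(\mathbf{X}(s_1),\dots,\mathbf{X}(s_k)).
\end{equation}
In case (i), $\mathbf{X}$ is a stationary {\rm MCLD}$(\mu)$ whose marginal law is the limit in Theorem~\ref{thm:critical}. In case (ii), $\mathbf{X}(s)=(2W(s)_+,0,0,\dots)$.
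\end{theorem}

\begin{remark}
In case (ii), the window process moves up at unit speed and jumps from $w>0$ to $-w$ at rate $2w$. A giant component grows and burns, and the graph is left at the dual subcritical point.
\end{remark}

Section~\ref{sec:discussion} reviews earlier work and outlines the proofs. Section~\ref{sec:static} studies the graph given the ages, and Section~\ref{sec:window} studies the limiting window process. Theorems~\ref{thm:critical}--\ref{thm:window} are proved in Section~\ref{sec:proofs}, and Theorem~\ref{thm:multiple} in Section~\ref{sec:multiple}.

\section{Discussion}\label{sec:discussion}

\subsection{Literature overview}
\noindent{\bf Self-organized criticality.} R\'ath and T\'oth \cite{RT09} and R\'ath \cite{R09} found the limiting densities of components of each fixed size in the two models. Crane, Freeman and T\'oth \cite{CFT15} found the limiting evolution of the component of a tagged vertex in the forest fire. Crane, R\'ath and Yeo \cite{CRY21} observed that, given the ages, the forest fire graph is $G(a)$, and they expressed criticality through the top eigenvalue. We take both ideas from their work. Their results give $\nu(a(t))=1+\oP(1)$, while Theorem~\ref{thm:window} gives the order and the law of the error.

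\medskip\noindent{\bf The size of the large components.} For $\lambda_n=n^{-\alpha}$, R\'ath \cite{R09} predicted that frozen components have size $n^{2\alpha}$ if $\alpha\le1/3$ and $n^{(1+\alpha)/2}$ if $\alpha\geq1/3$. Our results confirm the second scale for $1/3\le\alpha<1$, in both models. The MCLD and its window process are due to Martin and R\'ath \cite{MR17}, and its Feller property to R\'ath \cite{R19}. The closest earlier work is \cite{RSY26}, on the slightly subcritical regime of frozen percolation. We claim no novelty for the limiting processes. What we add is the convergence to them, with a proof of their stationary law.

\medskip\noindent{\bf Critical inhomogeneous graphs.} Aldous' limit is known for many inhomogeneous random graphs \cite{BHL10,BBSW14,BBBSW23,HS26}. Proposition~\ref{prop:static} is a result of this type. We prove it directly, because we need it for arbitrary ages and together with the eigenvector weights of the components.

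\subsection{Proof ideas}
The ages form a Markov process on their own. Between fires, $\nu$ increases at a rate of order one. When a large component burns, $\nu$ drops by the squared Perron-vector mass of that component. An exploration process shows that this mass is proportional to the size of the component, which gives the generator \eqref{eq:generator}.

The main difficulty is that the time from gelation to $t$ is infinite on the time scale of the window. We overcome it with an exponential Lyapunov function, whose drift is controlled uniformly over all ages. Every limit of $W_n$ is then a window process that has run since time $-\infty$ with tight marginals, and this forces it to be stationary. The Gaussian law comes from a reflection symmetry of \eqref{eq:intensity}.

\subsection{Open problems}
\begin{enumerate}[(i)]
\item We do not treat $n^{-1/3}\ll\lambda_n\ll1$. For the forest fire, the analogue of \cite{RSY26} should hold.
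\item Theorem~\ref{thm:multiple} gives only finite-dimensional convergence. We expect convergence in the Skorohod space of $\elltwo$-valued paths.
\item Our constants depend on $t$. It would be interesting to treat the stationary law of the forest fire on $n$ vertices, which amounts to letting $t\to\infty$ first.
\end{enumerate}

\section{The graph given the ages}\label{sec:static}

From now on $T=t+1$, and all ages lie in $[0,T]$. The constants $c,C>0$ may change from line to line, and depend neither on $n$ nor on the ages. All statements are for large $n$. By \eqref{eq:parameters},
\begin{equation}\label{eq:scales}
 N=o(n),\qquad n^2/N^3\to\kappa:=\sigma/\varphi,\qquad \lambda_nN^2/n=\mu\varphi .
\end{equation}
For $A\subset[n]$, let $a^A$ be obtained from $a$ by setting the ages in $A$ to zero. Put
\begin{equation}
 U(a)=\frac nN(\nu(a)-1),\qquad J_A=U(a)-U(a^A),\qquad x_A=\frac{|A|}{N}.
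\end{equation}
Since $K$ has non-negative entries, $J_A$ is non-negative and increasing in $A$.

\subsection{The conditional law}
Let $\mathscr{H}_u$ be the $\sigma$-field generated by the times, the struck vertices and the burnt sets of all fires up to time $u$. The next lemma is essentially from \cite{CRY21}.

\begin{lemma}\label{lem:conditional}
Given $\mathscr{H}_u$, the graph at time $u$ has law $\PR_{a(u)}$. Hence the ages form a Markov process, which jumps from $a$ to $a^A$ at rate $\lambda_n|A|\,\PR_a(A\text{ is a component})$.
\end{lemma}
\begin{proof}
Condition on all lightning clocks and use induction over the strikes. Between strikes, the independent edge arrivals turn $G(a)$ into the graph with the increased ages. When $i$ is struck, the event that its component is $A$ depends only on the pairs that meet $A$. So the other pairs keep their law. The pairs that meet $A$ are emptied, as required in $G(a^A)$.
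\end{proof}

\subsection{Spectral estimates}
Suppose that $\nu=\nu(a)\ge1/2$. Let $\theta$ be the Perron vector of $K$, normalized by $\sum_i\theta_i=n$. Put
\[
 \langle f,g\rangle=\frac1n\sum_if_ig_i,\qquad m_r=\frac1n\sum_i\theta_i^r,\qquad Q(A)=\sum_{i\in A}\theta_i^2 .
\]

\begin{lemma}\label{lem:spectral}
\begin{enumerate}[\rm(i)]
\item If $\nu\ge1/2$, then $a_i/(2T^2)\le\theta_i\le2a_i$, $\ 1\le m_2\le 2T$ and $m_2\le m_3\le2Tm_2$. Moreover, $K_{ij}\ge\theta_i\theta_j/(4Tn)$, and $K$ has norm at most $\nu-1/(4T)$ on $\theta^\perp$.
\item If $\nu\ge1/2$ and $q=Q(A)/(nm_2)$, then
\begin{equation}\label{eq:deletion}
 \nu q(1-C\sqrt q)\le\nu(a)-\nu(a^A)\le\nu q .
\end{equation}
In particular, $J_A\le4T^3x_A$.
\item If $\nu<1$, then $\E_a\sum_{\C}|\C|^2\le n/(1-\nu)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) We have $\nu\theta_i=n^{-1}\sum_j(a_i\wedge a_j)\theta_j\le a_i$, so $\theta_i\le2a_i\le2T$. With Cauchy--Schwarz, this gives the bounds on $m_2$ and $m_3$. Next, $a_i\wedge a_j\ge a_ia_j/T$ gives the bound on $K_{ij}$ and also $\nu\theta_i\ge a_im_2/(2T)$. As $\nu\le T$, the lower bound on $\theta_i$ follows.

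The symmetric matrix $K-\theta\theta^{\mathsf T}/(4Tn)$ has non-negative entries and vanishes in the rows with $\theta_i=0$. It has the eigenvector $\theta$ with eigenvalue $\nu-m_2/(4T)$, so this eigenvalue is its norm. On $\theta^\perp$ it agrees with $K$.

(ii) The matrix $K$ is positive semi-definite. Let $P$ be the projection onto the coordinates in $A$, and put $E=K^{1/2}PK^{1/2}$. Then $K(a^A)=(I-P)K(I-P)$ has the same top eigenvalue as $K-E$. For the Euclidean unit vector $v$ along $\theta$, we have $v^{\mathsf T}Ev=\nu q$, which gives the upper bound.

For the lower bound we may assume $\nu q\le1/(8T)$, by enlarging $C$. Write a unit vector as $y=\alpha v+\beta v'$, with $v'\perp v$ a unit vector. By (i),
\[
 y^{\mathsf T}(K-E)y\le\nu-\frac{\beta^2}{4T}-(1-\beta^2)\nu q+2|\beta|\sqrt{\nu q\|E\|}\le\nu-\nu q+8T\nu q\|E\| .
\]
Finally, $\|E\|\le\operatorname{tr}E=n^{-1}\sum_{i\in A}a_i\le C\sqrt q$, by (i) and Cauchy--Schwarz.

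(iii) Counting paths bounds the expected number of ordered connected pairs by $\sum_{r\ge0}\mathbf{1}^{\mathsf T}K^r\mathbf{1}\le n/(1-\nu)$.
\end{proof}

\subsection{The exploration process}

\begin{proposition}\label{prop:static}
Let $a=a^n$ be deterministic ages such that $U(a)\to u\in\R$ and such that $m_2$ and $m_3$ converge. Denote their limits by the same symbols. Then the ordered vector $(x_\C)_\C$ of $G(a)$ converges in law in $\elltwo$ to $\bxi^{\sigma'}(w)$, where $\sigma'=\sqrt{\kappa/m_3}$ and $w=um_2/m_3$. Moreover,
\begin{equation}\label{eq:mass}
 \sum_\C\big(Q(\C)-m_3|\C|\big)^2=\oP(N^2).
\end{equation}
\end{proposition}

\begin{algo}[Weighted exploration]\label{algo}
Initially all vertices are undiscovered. At step $k$:
\begin{itemize}
\item[(S1)] If no vertex is active, activate an undiscovered vertex with the largest $\theta$-value, and call it a \emph{root}.
\item[(S2)] Let $i_k$ be the vertex that has been active longest. Reveal its edges to undiscovered vertices, activate the neighbors found, and declare $i_k$ explored.
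\end{itemize}
\end{algo}
Let $\Delta_k$ be the total $\theta$-weight of the neighbors found at step $k$. Let $D_k$ be the set of active or explored vertices just before (S2), and let $\mathscr{F}_{k-1}$ be the information at that moment. Define
\begin{equation}
 S_k=\sum_{l\le k}(\Delta_l-\theta_{i_l}),\qquad \Sigma_k(g)=\sum_{l\le k}g_{i_l}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:static}]
Fix $L>0$. The estimates in Steps 1--3 are uniform over $k\le LN$.

\emph{Step 1: few vertices are active.} Each step finds at most $T$ neighbors in expectation, so $|D_k|=\OP(N)$. At least $n/(4T)$ vertices have $\theta_i\ge1/2$, so whp every root has $\theta_i\geq 1/2$. Since $K\theta=\nu\theta$,
\begin{equation}\label{eq:drift}
 \E[\Delta_k-\theta_{i_k}\mid\mathscr{F}_{k-1}]=(\nu-1)\theta_{i_k}-\sum_{j\in D_k}K_{i_kj}\theta_j+O(1/n).
\end{equation}
Also, $\Delta_k$ has bounded conditional fourth moments. Doob's inequality and \eqref{eq:scales} give $\max_k|S_k|=\OP(N^2/n+\sqrt N)=\OP(N^2/n)$.

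Let $R_k$ be the total weight of the roots so far. The active weight after step $k$ is $S_k+R_k$, and it vanishes when a component is completed. Hence
\begin{equation}\label{eq:min}
 0\le R_k+\min_{l\le k}S_l\le2T .
\end{equation}
So the number of roots and the active weight are $\OP(N^2/n)=\oP(N)$. A vertex with $\theta_j\le\delta$ is found at any given step with probability at most $a_j/n\le C\delta/n$. The expected number of such vertices found is therefore at most $C\delta LN$. As $\delta$ is arbitrary, the number of active vertices is $\oP(N)$.

\emph{Step 2: composition of the explored set.} We claim that, for deterministic and uniformly bounded vectors $g=g^n$,
\begin{equation}\label{eq:composition}
 \Sigma_k(g)=k\langle\theta,g\rangle+\oP(N).
\end{equation}
The $g$-weight found at step $l$ has conditional mean $(Kg)_{i_l}+O(|D_l|/n)$ and bounded conditional variance. By Step 1, the roots and the active vertices contribute $\oP(N)$. Hence $\Sigma_k(g)=\Sigma_k(Kg)+\oP(N)$, and so $\Sigma_k(g)=\Sigma_k(K^rg)+\oP(N)$ for every fixed $r$. Lemma~\ref{lem:spectral}\,(i) and $\|Kh\|_\infty\le T\langle h,h\rangle^{1/2}$ give
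\[
 \Big\|K^rg-\nu^r\frac{\langle\theta,g\rangle}{m_2}\theta\Big\|_\infty\le T\Big(1-\frac1{8T}\Big)^{r-1}\|g\|_\infty .
\]
Letting $n\to\infty$ and then $r\to\infty$ yields $\Sigma_k(g)=\langle\theta,g\rangle\Sigma_k(\theta)/m_2+\oP(N)$. The choice $g=\mathbf{1}$ shows that $\Sigma_k(\theta)=m_2k+\oP(N)$, and \eqref{eq:composition} follows.

\emph{Step 3: convergence of the walk.} Apply \eqref{eq:composition} to $g_j=(x\wedge a_j)\theta_j$. These vectors are Lipschitz in $x$, so the error is uniform over $x\in[0,T]$. Taking $x=a_{i_k}$ gives
\[
 \sum_{j\in D_k}K_{i_kj}\theta_j=\frac kn(K\theta^2)_{i_k}+\oP(N/n),
\]
where $\theta^2=(\theta_i^2)_i$. Note that $\langle\theta,K\theta^2\rangle=\nu m_3$. By \eqref{eq:composition} and summation by parts, the sum of \eqref{eq:drift} over the first $k$ steps equals
\[
 \frac{uN}{n}m_2k-\frac{m_3k^2}{2n}+\oP(N^2/n).
\]
The conditional variance of $\Delta_l$ is $(K\theta^2)_{i_l}+\oP(1)$, and these variances sum to $m_3k+\oP(N)$. The fourth-moment bound gives the Lindeberg condition. By the martingale functional central limit theorem, locally uniformly in $s$,
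\begin{equation}\label{eq:FCLT}
 \frac{n}{m_3N^2}S_{\lfloor sN\rfloor}\dto\sigma'B(s)+ws-\frac{s^2}2 .
\end{equation}

\emph{Step 4: component sizes.} By \eqref{eq:min}, the walk is at its running minimum whenever a component is completed. Between two completions it drops by at most $2T$. So \eqref{eq:FCLT} implies that the exploration intervals of the components, scaled by $N$, converge as a point process to the excursion intervals of the limit. For $\sigma'>0$ this is \cite[Lemmas 7 and 8]{A97}. For $\sigma'=0$ it is immediate, because the limit is positive on $(0,2w_+)$ and strictly decreasing afterwards.

Let $\tau$ be the first completion time after step $LN$. Then $\tau=\OP(N)$. Among the components explored by time $\tau$, those with $x_\C\le\delta$ contribute at most $\delta\tau/N$ to $\sum x_\C^2$. Also, \eqref{eq:composition} with $g=\theta^2$ gives \eqref{eq:mass} for the components explored by time $\tau$.

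Let $D$ be the set explored by time $\tau$. Given the exploration so far, the rest of the graph is distributed as $G(a^D)$ restricted to $[n]\setminus D$. Whp, the first $\lfloor LN\rfloor$ explored vertices have $Q\ge LN/2$. For large $L$, \eqref{eq:deletion} then gives $\nu(a^D)\le1-LN/(8Tn)$. By Lemma~\ref{lem:spectral}\,(iii) and \eqref{eq:scales}, the remaining components contribute at most $C/L$ to the conditional mean of $\sum x_\C^2$. Since $Q(\C)\le4T^2|\C|$, letting $\delta\to0$ and then $L\to\infty$ proves both claims.
\end{proof}

\subsection{Uniform bounds on the fires}
The next two lemmas hold also far from the window. The first uses random roots, as in the ghost-field method, and an exponential martingale in the spirit of \cite{NP10}.

\begin{lemma}\label{lem:upper}
Fix $b>0$ and put $F(a)=\E_a\sum_\C x_\C(\e^{bx_\C}-1)$. There are $A,C\ge1$ such that, whenever $\nu(a)\ge1/2$,
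\begin{equation}\label{eq:upper}
 F(a)+\E_a\Big[\Big(\sum_\C x_\C^2\Big)^2\Big]\le C\e^{AU(a)_+}.
\end{equation}
Moreover, for every $\varepsilon>0$ there is $M$ such that $F(a)\le\varepsilon$ whenever $\nu(a)\ge1/2$ and $U(a)\le-M$.
\end{lemma}
\begin{proof}
Sample $r=\lceil n/N\rceil$ independent uniform vertices, and let $D$ be the union of their components. We first show that, for a large constant $C_0$,
\begin{equation}\label{eq:tail}
 \PR(|D|\ge k)\le2\e^{-ck^3/n^2}\qquad\text{for }C_0(1+U_+)N\le k\le n .
\end{equation}
Condition on the set $\mathcal{R}$ of sampled vertices. Make all of them active, and run (S2) until no vertex is active. Let $Y_l$ be the active weight after step $l$, and let $Q_l=\Sigma_l(\theta^2)$. By \eqref{eq:scales}, $k\ge4r$.

If $|D|\geq k$, then the first $k$ explored vertices span a forest rooted at $\mathcal{R}$. Put $k'=k-|\mathcal{R}|$. There are at most $n^{k'}/k'!$ possible vertex sets, and at most $k^{k'}$ such forests on each. The edge from a non-root $j$ to its parent is present with probability at most $a_j/n$. So the probability that some such forest has more than $k/2$ vertices of age below $\delta$ is at most $(\e T)^k\delta^{k/4}$. This is at most $\e^{-k}$ for a small constant $\delta$. Outside this event, Lemma~\ref{lem:spectral}\,(i) gives $Q_k\ge c_1k$.

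Let $0\le z\le1$. Since $\e^{z\theta_j}-1\le(z+Cz^2)\theta_j$ and $K_{ij}\ge\theta_i\theta_j/(4Tn)$,
\[
 \E[\e^{z\Delta_l}\mid\mathscr{F}_{l-1}]\le\exp\Big(z\theta_{i_l}\Big(\nu+Cz-\frac{Q_l}{4Tn}\Big)\Big).
\]
Hence, with $\eta=(\nu-1)_+$,
\[
 \exp\Big(zY_l+z\sum_{l'\le l}\theta_{i_{l'}}\Big(\frac{Q_{l'}}{4Tn}-\eta-Cz\Big)\Big)
\]
is a supermartingale up to the end of the exploration. Its initial value is at most $\e^{2Tzr}$. Now $\sum_{l\le k}\theta_{i_l}Q_l\ge Q_k^2/(4T)$. So on $\{|D|\ge k,\ Q_k\ge c_1k\}$, the exponent at step $k$ is at least
\[
 z\big(c_2k^2/n-2Tk(\eta+Cz)\big).
\]
Choose $z=c_3k/n$ with $c_3$ small. For large $C_0$, the exponent is then at least $zc_2k^2/(2n)$, and $2Tr\le c_2k^2/(4n)$ by \eqref{eq:scales}. Markov's inequality gives \eqref{eq:tail}.

Given the graph, a component $\C$ is contained in $D$ with probability at least $\min(1,x_\C)/2$. The functions $\psi(x)=(1+x)(\e^{bx}-1)$ and $x+x^2$ are superadditive. Therefore
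\[
 F(a)\le2\E[\psi(x_D)],\qquad \sum_\C x_\C^2\le2\E[x_D+x_D^2\mid G(a)].
\]
By \eqref{eq:tail} and \eqref{eq:scales}, $\PR(x_D\ge x)\le C\e^{-cx^3}$ for $x\ge C_0(1+U_+)$. With Jensen's inequality, this gives \eqref{eq:upper}.

If $U<0$, then Lemma~\ref{lem:spectral}\,(iii) gives $\E[x_D]\le r/(N(1-\nu))\le C/|U|$. By the tail bound, $\psi(x_D)$ is uniformly integrable over $U\le0$. This proves the last claim.
\end{proof}

\begin{lemma}\label{lem:lower}
For every $H>0$ there is $M$ such that $\E_a\sum_\C x_\C\ind{J_\C\ge1}\ge H$ whenever $U(a)\ge M$ and $n$ is large.
\end{lemma}
\begin{proof}
Multiply all ages by a common factor, at most one, to obtain ages $a'$ with $U(a')=M$. This does not change $\theta$, and we can couple so that $G(a')\subset G(a)$.

Any sequence of such $a'$ has a subsequence to which Proposition~\ref{prop:static} applies, with $w\ge M/(2T)$ and $\sigma'\le\sqrt\kappa$. If $M$ is large, then \eqref{eq:BM} is positive on $[1,3w/2]$ with probability at least $3/4$, uniformly over these parameters. So for large $n$, with probability at least $1/2$, $G(a)$ has a component with
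\[
 x_\C\ge M/(2T)\qquad\text{and}\qquad Q(\C)\ge MN/(4T).
\]
For large $M$, such a component contains a set $A$ with $4TN\le Q(A)\le4TN+4T^2$. By \eqref{eq:deletion}, $J_\C\ge J_A\ge2-o(1)$. The expectation is therefore at least $M/(4T)$.
\end{proof}

\section{The limiting window process}\label{sec:window}

\begin{proposition}\label{prop:window}
Let $\sigma\in\{0,1\}$ and $\mu>0$.
\begin{enumerate}[\rm(i)]
\item The martingale problem for \eqref{eq:generator} is well posed.
\item The density $p(w)=\sqrt{\mu/\pi}\,\e^{-\mu(w+\sigma\mu)^2}$ is stationary.
\item Suppose that $(W(s))_{s\in\R}$ solves the martingale problem on every half-line $[s_0,\infty)$, and that the laws of $W(s)$, $s\in\R$, are tight. Then each $W(s)$ has density $p$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) For $\sigma=0$, $\mathscr{L}f(w)=f'(w)+2\mu w_+(f(-w)-f(w))$. The jump rate is bounded on each half-line $(-\infty,M]$, and the process rises at unit speed, so the claim is clear.

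For $\sigma=1$, downward jumps of size $x$ occur at rate $\rho(w,x)=\mu x\Pi(w,x)$. We have $\partial_w\rho=(x^2/2-wx)\rho$. For $w\le0$, the exponential factor in \eqref{eq:intensity} is at most $\e^{-x^3/6-xw^2/2}$. Together with the bound on $\Psi$, this gives, for every $M$,
\begin{equation}\label{eq:Lipschitz}
 \sup_{w\le M}\int_0^\infty x\big(\rho(w,x)+|\partial_w\rho(w,x)|\big)\dif x<\infty .
\end{equation}
Let $\mathcal{N}$ be a unit-rate Poisson measure on $(0,\infty)^3$, and consider
\[
 W(s)=W(0)+s-\int x\,\ind{v\le s,\ y\le\rho(W(v-),x)}\,\mathcal{N}(\dif v,\dif x,\dif y).
\]
Any solution satisfies $W(s)\le W(0)+s$. By \eqref{eq:Lipschitz}, Picard iteration and Gronwall's lemma in $L^1$ give existence and pathwise uniqueness. The equation is equivalent to the martingale problem \cite{K11}.

(ii) The operator $\mathscr{L}$ maps $C_c^\infty$ into $C_0$ and satisfies the positive maximum principle. By (i) and Echeverr\'ia's theorem \cite[Theorem 4.9.17]{EK86}, it suffices to show that $\int p\,\mathscr{L}f=0$ for $f\in C_c^\infty$. Integration by parts gives
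\begin{equation}\label{eq:parts}
 \int pf'=\int2\mu(y+\sigma\mu)\,p(y)f(y)\,\dif y .
\end{equation}
For $\sigma=0$, the density $p$ is even. The jump part equals $\int2\mu((-y)_+-y_+)p(y)f(y)\,\dif y$, which cancels \eqref{eq:parts}.

For $\sigma=1$, note that $p(w)$ is proportional to $\exp((w^3-(w+2\mu)^3)/6)$. So \eqref{eq:intensity} gives the reflection identity
\begin{equation}\label{eq:reflection}
 p(y+x)\,\rho(y+x,x)=p(y)\,\rho(-y-2\mu,x).
\end{equation}
Indeed, both sides equal the same function of $x$ multiplied by $\exp((y^3-(y+x+2\mu)^3)/6)$. Therefore
\[
 \int p(w)\int_\varepsilon^\infty\rho(w,x)\big(f(w-x)-f(w)\big)\dif x\,\dif w
 =\int p(y)f(y)\int_\varepsilon^\infty\big(\rho(-y-2\mu,x)-\rho(y,x)\big)\dif x\,\dif y .
\]
Let $\varepsilon\to0$. The left side converges to the jump part of $\int p\,\mathscr{L}f$, by \eqref{eq:Lipschitz}, \eqref{eq:reflection} and dominated convergence. The inner integral on the right is bounded on the support of $f$, because $|\partial_w\rho|=O(x^{-1/2})$ as $x\to0$. By \eqref{eq:JS}, it converges to $-2\mu(y+\mu)$. This cancels \eqref{eq:parts}.

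(iii) Let $(P_s)_{s\geq0}$ be the transition semigroup. We claim that, for each $M\ge1$, there are $S>0$, $c_M\in(0,1)$ and a probability measure $\chi$ such that
\begin{equation}\label{eq:Doeblin}
 P_S(w,\cdot)\ge c_M\,\chi\qquad\text{for all }|w|\le M .
\end{equation}

For $\sigma=0$, take $S=4M$. The level $y$ from which the first jump occurs has a density bounded below on $[3M/2,3M]$. If $4M+w-2y\le0$, there is no second jump before time $S$, and $W(S)=4M+w-2y$. So $W(S)$ has a density bounded below on $[-M,0]$.

For $\sigma=1$, take $S=1$ and let $\tau$ be the time of the first jump larger than $1$. Consider the process with these jumps suppressed. By \eqref{eq:Lipschitz}, there is $M'$ such that it stays in $[-M',M+1]$ during $[0,1]$ with probability at least $1/2$. On this interval the total rate of large jumps is bounded, and $\rho$ is positive and continuous. Hence $(\tau,W(\tau))$ has a density bounded below on $[0,1]\times[-M'-2,-M'-1]$, uniformly in $|w|\le M$. The strong Markov property gives \eqref{eq:Doeblin}.

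Now let $d_s$ be the total variation distance between the law of $W(s)$ and $p$. Given $\varepsilon>0$, choose $M$ such that all these laws give mass at most $\varepsilon$ to the complement of $[-M,M]$. The positive and negative parts of their difference each have mass at least $d_s-\varepsilon$ in $[-M,M]$. By \eqref{eq:Doeblin}, $d_{s+S}-\varepsilon\le(1-c_M)(d_s-\varepsilon)$. Iterating from the distant past gives $d_s\le\varepsilon$ for all $s$.
\end{proof}

\section{Proofs of Theorems \ref{thm:critical}, \ref{thm:rare} and \ref{thm:window}}\label{sec:proofs}

Write $U_u=U(a(u))$. Suppose that $\nu\ge1/2$, so that $\nu$ is a simple eigenvalue. Between fires, its time derivative is $(\sum_i\theta_i)^2/(n\sum_i\theta_i^2)=1/m_2$. This holds in both models, since $\theta$ vanishes on dead vertices. By Lemma~\ref{lem:conditional} and \eqref{eq:scales}, the generator of the ages maps $f(U)$ to $(n/N)\mathscr{A}f$, where
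\begin{equation}\label{eq:A}
 \mathscr{A}f(a)=\frac{f'(U)}{m_2}+\mu\varphi\,\E_a\sum_\C x_\C\big(f(U-J_\C)-f(U)\big).
\end{equation}

\subsection{The graph stays in the window}

\begin{lemma}\label{lem:Lyapunov}
There are $A,H\ge1$ such that $V(U)=\e^{-U}+H\e^{AU}$ satisfies $\mathscr{A}V\le-V/(4T)+C$ whenever $\nu\ge1/2$.
\end{lemma}
\begin{proof}
Take $A$ from Lemma~\ref{lem:upper} with $b=4T^3$. Put $f_+=\e^{AU}$ and $f_-=\e^{-U}$. Since $m_2\ge1$,
\[
 \mathscr{A}f_+\le f_+\Big(A-\frac{\mu\varphi}2\,\E_a\sum_\C x_\C\ind{J_\C\ge1}\Big).
\]
By Lemma~\ref{lem:lower}, the bracket is at most $-1$ for large $U$. Hence $\mathscr{A}f_+\le-f_++C$.

Since $m_2\le2T$ and $J_\C\le bx_\C$,
\[
 \mathscr{A}f_-\le f_-\Big(-\frac1{2T}+\mu\varphi F(a)\Big).
\]
By Lemma~\ref{lem:upper}, there is $M$ such that the bracket is at most $-1/(4T)$ for $U\le-M$. For $U>-M$, the right side is at most $C(1+f_+)$. Hence $\mathscr{A}f_-\le-f_-/(4T)+C(1+f_+)$. Now take $H$ large.
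\end{proof}

\begin{proposition}\label{prop:tight}
There is $C$ such that $\limsup_{n\to\infty}\sup_{(1+t)/2\le u\le T}\PR(|U_u|>x)\le C\e^{-x}$ for all $x>0$.
\end{proposition}
\begin{proof}
Fix $\delta>0$ with $\delta<\min(1/4,(t-1)/(16T))$, and put $t_0=1-\delta$. A vertex that burns before $t_0$ lies in a struck component of the graph formed by all edge arrivals up to $t_0$. This is a subcritical Erd\H{o}s--R\'enyi graph, so the expected number of such vertices is at most $\lambda_nn/\delta=o(n)$. Hence, whp,
\[
 1-2\delta\le\nu(a(t_0))\le1 .
\]
Condition on $\mathscr{H}_{t_0}$ and assume this event. Then $V(U_{t_0})\le\e^{2\delta n/N}+H$.

Let $\zeta$ be the first time after $t_0$ at which $\nu<1/2$. By Lemma~\ref{lem:Lyapunov} and Dynkin's formula,
\[
 \e^{n/(2N)}\,\PR(\zeta\le T)\le\E[V(U_{\zeta\wedge T})]\le\e^{2\delta n/N}+H+CTn/N .
\]
Since $n/N\to\infty$, it follows that $\PR(\zeta\le T)\to0$. Dynkin's formula for $\e^{un/(4TN)}V(U_u)$ gives
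\[
 \E[V(U_u)\ind{\zeta>u}]\le\e^{-(u-t_0)n/(4TN)}\big(\e^{2\delta n/N}+H\big)+C .
\]
For $u\ge(1+t)/2$, the right side is bounded, by the choice of $\delta$. Finally, $V(U)\ge\e^{|U|}$.
\end{proof}

For frozen percolation, this shows that the fraction of living vertices at time $t$ tends to $1/t$. So in both models the empirical age measure at time $t$ converges in probability to $\pi_t$.

\subsection{Convergence of the window process}

\begin{proof}[Proof of Theorem~\ref{thm:window}]
\emph{Step 1: localization.} Fix $L>0$. Let $\tau_M$ be the first $s\ge-L$ with $|W_n(s)|>M$. By Proposition~\ref{prop:tight}, $W_n(-L)$ is tight. By Lemma~\ref{lem:Lyapunov}, the stopped process $V(U)$ increases in mean by at most $CL$ during $[t_n(-L),t_n(L)]$. Markov's inequality gives
\begin{equation}\label{eq:containment}
 \lim_{M\to\infty}\limsup_{n\to\infty}\PR(\tau_M\le L)=0 .
\end{equation}
Before $\tau_M$, vertices burn at mean rate $\mu N\E_a\sum_\C x_\C^2$ per unit of $s$. By \eqref{eq:upper} this is $O(N)=o(n)$. So the empirical age measure converges to $\pi_t$ in probability, uniformly over $s\in[-L,L]$.

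\emph{Step 2: the generator.} Let $a=a^n$ be deterministic ages whose empirical measure tends to $\pi_t$, and suppose that $w_n:=\varphi\bar m_2U(a)\to w$. Extend $\theta$ to the function
\[
 x\mapsto\frac1{\nu n}\sum_j(x\wedge a_j)\theta_j ,
\]
which is $2$-Lipschitz on $[0,T]$. Every subsequential uniform limit solves \eqref{eq:theta-t}, and hence equals $\theta_t$. So $m_2\to\bar m_2$ and $m_3\to1/\varphi$. By \eqref{eq:scales} and Proposition~\ref{prop:static},
\begin{equation}\label{eq:static-limit}
 \text{the ordered vector }(x_\C)_\C\text{ converges in law to }\bxi^\sigma(w).
\end{equation}
Moreover, \eqref{eq:deletion} and \eqref{eq:mass} give $\sum_\C(\varphi\bar m_2J_\C-x_\C)^2\pto0$. Here we use that $q\le Cx_\C N/n$ tends to zero in probability, uniformly over the components.

By \eqref{eq:A}, the generator on the time scale $s$ maps $f(W_n)$ to
\[
 \mathscr{L}_nf(a)=\frac{\bar m_2}{m_2}f'(w_n)+\mu\,\E_a\sum_\C x_\C\big(f(w_n-\varphi\bar m_2J_\C)-f(w_n)\big).
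\]
For $f\in C_c^\infty$, the map $(w,\mathbf{x})\mapsto\sum_ix_i(f(w-x_i)-f(w))$ is continuous on $\R\times\elltwo$. The sum in $\mathscr{L}_nf$ is bounded by $C\sum_\C x_\C^2$, which is uniformly integrable by \eqref{eq:upper}. Hence
\begin{equation}\label{eq:generator-limit}
 \mathscr{L}_nf(a)\to\mathscr{L}f(w).
\end{equation}

\emph{Step 3: identification of the limit.} Before $\tau_M$, $\mathscr{L}_nf$ is uniformly bounded. Together with \eqref{eq:containment}, this gives tightness of $W_n$ in the Skorohod space \cite[Theorems 3.9.1 and 3.9.4]{EK86}. The convergence \eqref{eq:generator-limit} holds along every sequence as in Step 2. By Step 1, therefore,
\[
 \sup_{-L\le s<\tau_M\wedge L}\big|\mathscr{L}_nf(a(t_n(s)))-\mathscr{L}f(W_n(s))\big|\pto0 .
\]
So every subsequential limit $W$ solves the martingale problem for $\mathscr{L}$, started at time $-L$ and stopped on leaving $[-M,M]$, for all but countably many $L$ and $M$. Hence it solves the unstopped problem on every half-line.

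The constant in Proposition~\ref{prop:tight} does not depend on $s$, so the laws of $W(s)$, $s\in\R$, are tight. By Proposition~\ref{prop:window}, $W$ is the stationary window process and has marginal density $p$. Finally, condition on $\mathscr{H}_{t_n(s)}$. Lemma~\ref{lem:conditional} and \eqref{eq:static-limit} then give \eqref{eq:joint}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:critical} and \ref{thm:rare}]
Take $s=0$ in \eqref{eq:joint}. In case (ii), $W(0)$ has the law of $Z/\sqrt2$, so $2W(0)_+N$ has the law of $Z_+\sqrt{2\varphi n/\lambda_n}$.
\end{proof}

\section{Joint convergence at multiple times}\label{sec:multiple}

In case (ii), \eqref{eq:joint} says that $\mathbf{X}_n(s)-\bxi^0(W_n(s))\pto0$ for each $s$. So Theorem~\ref{thm:multiple} follows from Theorem~\ref{thm:window}. We assume case (i) from now on. As in \cite[Section 8]{DHLS17}, we compare the graph process with a modification that is an exact coalescent.

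\subsection{The modified process}
Let $I=[t_n(s_1),t_n(s_k)]$, an interval of length $h=O(n^{-1/3})$.

\begin{algo}[Frozen copy]
Start from the graph at time $t_n(s_1)$ and use the same clocks. A vertex that burns in this process during $I$ is dead from then on, and all clocks that involve it are ignored.
\end{algo}

Let $\bar{\mathbf{X}}_n(s)$ be the ordered sizes, divided by $N$, of the living components of the frozen copy at time $t_n(s)$. On the time scale $s$, blocks of masses $x$ and $y$ merge at rate $xyN^3/(\varphi n^2)=xy$. A block of mass $x$ is deleted at rate $\mu x$. So $\bar{\mathbf{X}}_n$ is exactly an MCLD$(\mu)$.

\begin{lemma}\label{lem:coupling}
For each $s\in[s_1,s_k]$, $\|\mathbf{X}_n(s)-\bar{\mathbf{X}}_n(s)\|_2\pto0$.
\end{lemma}
\begin{proof}
Dead vertices, counted as singletons, change the vector by at most $\sqrt n/N\to0$. This proves the lemma for frozen percolation, so consider the forest fire.

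Let $G^+$ be the graph at time $t_n(s_1)$ together with all edges whose clocks ring during $I$. Given $\mathscr{H}_{t_n(s_1)}$, it is distributed as $G(a+h\mathbf{1})$, where $a=a(t_n(s_1))$. We have $\nu(a+h\mathbf{1})\le\nu(a)+h$. By Proposition~\ref{prop:tight} and \eqref{eq:upper}, the sum of its squared component sizes is $\OP(n^{4/3})$.

Let $\mathcal{B}$ be the set of vertices that die in the frozen copy. Each of them lies in a component of $G^+$ that is struck during $I$. Hence $|\mathcal{B}|=\OP(\lambda_nh\,n^{4/3})=\OP(n^{2/3})$.

Call an edge arrival \emph{late} if one of its endpoints is already dead in the frozen copy. Given the frozen copy, the late arrivals and the strikes on dead vertices are independent Poisson processes. Whp, the following two statements hold.
\begin{enumerate}[(a)]
\item No vertex of $\mathcal{B}$ both meets a late edge and is struck after its death. The conditional mean number of exceptions is at most $|\mathcal{B}|\,h\cdot\lambda_nh=\oP(1)$.
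\item No late edge with both endpoints in $\mathcal{B}$ shares an endpoint with another late edge. The conditional mean number of exceptions is at most $|\mathcal{B}|^2(h/n)\cdot2h=\oP(1)$.
\end{enumerate}

On this event, the forest fire graph equals the frozen copy plus some late edges, throughout $I$. We check this by induction over the strikes. A strike on a dead vertex removes no edge, by (a). A strike on a living vertex kills its component $\C$ in the frozen copy, so $\C\subset\mathcal{B}$. By (b), each late edge at $\C$ leads to a dead vertex that has no other edge. So the fire deletes exactly the edges of $\C$ and these pendant late edges.

At time $t_n(s)$, let $\mathbf{y}$ be the vector of component sizes of the frozen copy, with dead vertices as singletons. Let $\mathbf{d}$ be the indicator vector of these singletons. Then $\|\mathbf{y}\|_2^2=\OP(n^{4/3})$ and $\|\mathbf{d}\|_2^2\le|\mathcal{B}|$. Given the frozen copy, pairs of blocks are joined by late edges independently, with probabilities at most the entries of
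\[
 \Gamma=\frac hn\big(\mathbf{y}\mathbf{d}^{\mathsf T}+\mathbf{d}\mathbf{y}^{\mathsf T}\big),\qquad\text{and}\qquad \|\Gamma\|\le\frac{2h}n\|\mathbf{y}\|_2\|\mathbf{d}\|_2=\OP(n^{-1/3}).
\]
By counting paths, adding all late edges increases the sum of squared sizes by at most
\[
 \sum_{r\ge1}\mathbf{y}^{\mathsf T}\Gamma^r\mathbf{y}=\OP(n)=\oP(N^2)
\]
in conditional mean. When one size vector is obtained from another by merging blocks, the squared $\ell^2$-distance between their orderings is at most the difference of their squared norms \cite[Lemma 17]{A97}. This completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:multiple}}
By \eqref{eq:joint} and Lemma~\ref{lem:coupling}, $\bar{\mathbf{X}}_n(s_1)\dto\bxi^1(W)$, with $W$ as in Theorem~\ref{thm:critical}. By the Feller and Markov properties, the finite-dimensional distributions of $\bar{\mathbf{X}}_n$ converge to those of an MCLD$(\mu)$ started at time $s_1$ from this law. Lemma~\ref{lem:coupling} transfers the convergence to $\mathbf{X}_n$. By \eqref{eq:joint}, the limit has the law of $\bxi^1(W)$ at every time. So this law is stationary for MCLD$(\mu)$. \qed

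\end{document}
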